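# Superconformal algebras without a grading

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the finitely generated simple Lie superalgebras of linear growth that contain the Witt algebra. No grading is assumed, and nothing is assumed about the action of $L_0$. They are the twisted forms of the Witt, special, contact and Cheng–Kac superalgebras over affine curves étale over $\mathbb C^\times$. As an application we classify the $\mathbb Z$-graded superconformal algebras whose grading need not be inner. The conjectured list for this class misses exactly one infinite family.

## 1. Introduction

We work over $\mathbb C$. Put $A=\mathbb C[t^{\pm1}]$ and $\partial=d/dt$. Let $\mathfrak w=A\partial$ be the Witt algebra, with basis $e_k=t^{k+1}\partial$.

Kac and van de Leur [KL] call a Lie superalgebra $L$ *superconformal* if it is simple, contains $\mathfrak w$, and has *linear growth*. The last condition means that, for each finite subset of $L$, the brackets of length at most $n$ in its elements span a space of dimension $O(n)$.

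### Previous results

Kac and van de Leur conjectured a list of the superconformal algebras that are graded by $\operatorname{ad}e_0$. Cheng and Kac [ChK] added one algebra to it. Fattori and Kac [FK] classified the finite simple Lie conformal superalgebras, and Billig [B] proved a locality theorem in the graded case.

The best result so far is due to Chen, Liu and Yang [CLY, Theorem 1.2]. They assume that $L\supset\mathfrak w$ is simple and that $\operatorname{ad}e_0$ is diagonalizable, with bounded multiplicities and with eigenvalues in finitely many cosets of $\mathbb Z$. They prove that $L$ is then one of
$$W(N)\ (N\ge0),\qquad S(N;\gamma)\ (N\ge2,\ \gamma\in\mathbb C),\qquad K^\pm(N)\ (N\ge1),\qquad CK(6).\tag{1}$$

Here $W(N)=\operatorname{Der}(A\otimes\Lambda(\xi_1,\dots,\xi_N))$, and $S(N;\gamma)$ is the derived algebra of the stabilizer in $W(N)$ of the volume form $t^\gamma dt\,d\xi$. The algebras $K^+(N)$ and $K^-(N)$ are the simple contact algebras, untwisted and twisted by a reflection respectively.

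The arguments of [B] and [CLY] rest on the weight spaces of $e_0$. They leave two problems.

1. Classify superconformal algebras when no grading is given.
2. Decide the conjecture in the form stated by Martínez, Mathieu and Zelmanov [MMZ]. This form says that (1) contains every simple $\mathbb Z$-graded $L\supset\mathfrak w$ with $\dim L_i$ bounded. The grading need not come from $e_0$.

We solve the first problem for finitely generated algebras. We answer the second in the negative and give the correct list.

### New results

Write $\partial_i=\partial/\partial\xi_i$ and $\nu=\xi_1\cdots\xi_N$. Let $\mathfrak s$ be one of the following simple linearly compact Lie superalgebras of formal vector fields in $x,\xi_1,\dots,\xi_N$. We grade it by $\deg\xi_i=1$ and $\deg x=d$.

| $\mathfrak s$ | $d$ | $G_{\mathfrak s}$ | $I_{\mathfrak s}$ |
|---|---|---|---|
| $W(1,N)$, $N\ge0$, $N\ne1$ | 1 | $GL_N$ | $GL_N$ |
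| $S(1,N)$, $N\ge3$ odd | 1 | $GL_N$ | $SL_N$ |
| $S(1,N)$, $N\ge4$ even | 1 | $GL_N\ltimes\mathbb G_a$ | $SL_N$ |
| $S(1,2)$ | 2 | $SO_4$ | $SL_2$ |
| $K(1,N)$, $N\ge1$ | 2 | $O_N$ | $SO_N$ |
| $E(1,6)$ | 2 | $SO_6$ | $SO_6$ |

Here $S(1,N)$ is the derived algebra of the divergence-free fields. We omit $W(1,1)$ because it is isomorphic to $K(1,2)$.

The group $G_{\mathfrak s}$ acts on $\mathfrak s$ and fixes $\partial_x$. The action is by linear substitutions in the $\xi_i$, with two exceptions:

- $\mathbb G_a$ acts by the automorphisms $\exp(c\operatorname{ad}\nu\partial_x)$.
- For $S(1,2)$, the second factor of $SO_4=(SL_2\times SL_2)/\pm1$ integrates the outer derivations. It contains $\mathbb G_a$ and the scalar substitutions.

The subgroup $I_{\mathfrak s}$ is normal, connected and reductive. Its Lie algebra consists of inner derivations of degree $0$.

Let $X$ be a connected smooth affine curve with an étale map $t:X\to\mathbb C^\times$, not necessarily finite. Curves of every genus occur. Let $P=\operatorname{Spec}B\to X$ be a $G_{\mathfrak s}$-torsor with a *connection*, that is, an invariant derivation $b\mapsto b'$ of $B$ extending $d/dt$. Define
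$$H=\{s\in(B\hat\otimes\mathfrak s)^{G_{\mathfrak s}}:\ s'=[\partial_x,s]\},\qquad \mathfrak L(\mathfrak s,X,P)=[H,H].\tag{2}$$
For trivial $P$, Taylor expansion identifies $H$ with the vector fields of type $\mathfrak s$ with coefficients in $\mathcal O(X)\otimes\Lambda(\xi)$. In general $H$ is a twisted form of that algebra.

Let $U_n\subset U(\mathfrak w)$ be the span of the products of at most $n$ factors from $e_{-2},\dots,e_2$. For a $\mathfrak w$-module $M$ put
$$\mu(M)=\sup_V\ \liminf_{n\to\infty}\frac{\dim U_nV}{n},$$
where $V$ runs over the finite-dimensional subspaces of $M$.

**Theorem A.** *For a simple Lie superalgebra $L\supset\mathfrak w$ the following are equivalent:*

1. *$L$ is finitely generated and has linear growth;*
2. *$\mu(L)<\infty$;*
3. *$L\cong\mathfrak L(\mathfrak s,X,P)$ for some $\mathfrak s$, $X$ and $P$.*

*Every $\mathfrak L(\mathfrak s,X,P)$ is simple and contains $\mathfrak w$.*

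In particular, a finitely generated simple Lie algebra of linear growth that contains $\mathfrak w$ is a Krichever–Novikov algebra $\operatorname{Der}\mathcal O(X)$.

For even $N\ge2$, let $S^{\log}(N)$ be the derived algebra of the stabilizer in $W(N)$ of
$$(1-t^{-1}\xi_1\cdots\xi_N)\,dt\,d\xi .$$
This is a variant of the algebra $\tilde S_N$ of [FK]. The factor $t^{-1}$ gives the volume form a nonzero residue.

**Theorem B.**

(a) *If $L$ satisfies the conditions of Theorem A and $\operatorname{ad}e_0$ is locally finite, then $L$ is isomorphic to an algebra in (1) or to some $S^{\log}(N)$. This applies to every simple $\mathbb Z$-graded $L$ with $\dim L_i$ bounded that contains $\mathfrak w$ as a graded subalgebra.*

(b) *Each $S^{\log}(N)$ is such a $\mathbb Z$-graded algebra. It has no even ad-diagonalizable element with finite-dimensional eigenspaces. Hence it is not isomorphic to any algebra in (1).*

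Theorem B contains the classification theorem of [CLY], and our proof does not use that theorem. Part (b) refutes the formulation in [MMZ], but not the original conjecture, in which $e_0$ is diagonalizable.

Some finiteness hypothesis is needed in Theorem A, since $\bigcup_N W(N)$ is superconformal. We do not determine all isomorphisms among the algebras (2).

### Method

The guiding idea comes from Chang and Pianzola [CP], who build on [KLP]. They regard twisted superconformal algebras as forms over the *differential* ring $(A,\partial)$. They classify these forms by torsors under a finite-dimensional group, and they recover the base ring as a centroid.

We apply this to an algebra that is not known in advance to be a form of anything. From $L$ we construct a conformal superalgebra over $(A,\partial)$ and split it by a Picard–Vessiot extension, which replaces the finite covers of [CP]. Its ring of scalars produces the curve $X$.

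## 2. Conventions and quoted results

Ideals are $\mathbb Z/2$-graded. A *conformal superalgebra over a differential ring $B$* [KLP] is a Lie conformal superalgebra, with translation $D$ and products $a_{(n)}c$ for $n\ge0$, which is also a $B$-module and satisfies
$$D(ba)=b'a+bDa,\qquad a_{(n)}(bc)=b\,a_{(n)}c,\qquad (ba)_{(n)}c=\sum_{j\ge0}\frac{b^{(j)}}{j!}\,a_{(n+j)}c .\tag{3}$$
These formulas also define extension of scalars. Ideals are required to be $B[D]$-submodules. The operators $D$ and $a_{(0)}$ are derivations of all the products.

Let $R$ be a conformal superalgebra over $\mathbb C$. A *Virasoro element* of $R$ is an even element $\ell$ such that $\ell_{(0)}=-D$ on $R$, $\ell_{(1)}\ell=-2\ell$, and $\ell_{(n)}\ell=0$ for $n\ge2$.

Suppose $R=\mathbb C[D]\otimes V$ with $\dim V<\infty$. Its *annihilation algebra* is $\mathfrak a=\prod_{n\ge0}V_n$, with
$$(Dr)_n=-nr_{n-1},\qquad [r_m,q_n]=\sum_j\binom mj(r_{(j)}q)_{m+n-j}.$$
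It acts on $R$, with $r_n$ acting as $r_{(n)}$.

We use the following results.

**(Q1)** [BF, Theorem 3.3 and Corollary 3.4]. Call a $\mathfrak w$-module *differentiable* if, for some $m$, it is killed by $\sum_{i=0}^m(-1)^i\binom mi e_{k-i}e_{s+i}$ for all $k,s\in\mathbb Z$. A weight module with bounded multiplicities and weights in one coset of $\mathbb Z$ is differentiable. An extension of two differentiable modules is differentiable.

**(Q2)** [FK]. A finite simple conformal superalgebra $R$ over $\mathbb C$ is free over $\mathbb C[D]$. Either $\mathfrak a=\mathfrak g[[x]]$ with $\mathfrak g$ finite-dimensional, or $\mathfrak a$ modulo its center is an algebra $\mathfrak s$ in the table. The center is zero unless $R=K_4'$.

Conversely, each $\mathfrak s$ comes from one of $W_N$, $S_{N,0}$, $K_N$, $K_4'$, $CK_6$. The group $G_{\mathfrak s}$ acts on this $R$ and fixes a Virasoro element $\ell$ for which $\ell_0$ maps to $\partial_x$. This is read off from the defining formulas in [FK, ChK], and from [KLP] for $SO_4$. For $S_{N,0}$ one takes the Virasoro element with coefficients $f\partial_x+\frac1Nf'\sum\xi_i\partial_i$; these commute with $\nu\partial_x$.

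**(Q3)** [CK1, Proposition 2.1 and Table 1], [CK2, Proposition 1.8]. Continuous automorphisms of $\mathfrak s$ preserve the filtration $\mathfrak s_{\ge j}$. Each is uniquely of the form $\exp(y)g$, where $y$ is an even derivation raising the filtration and $g$ preserves the grading. The group of such $g$ is:

- $GL_1\times GL_N$ in the first three rows of the table;
- $\mathbb C^\times\!\cdot SO_4$, $\mathbb C^\times\!\cdot O_N$ and $\mathbb C^\times\!\cdot SO_6$ in the last three.

Derivations of positive degree are inner, up to multiples of $\operatorname{ad}\nu\partial_x$ when $\mathfrak s=S(1,N)$ with $N\ge3$.

**(Q4)** [P, Theorem 3.1]. Every torsor under a connected reductive group scheme over $A$ is trivial.

We also use basic facts on local fields [K] and on Picard–Vessiot theory [PS].

## 3. Modules of linear growth

A $\mathfrak w$-module is called *trivial* if $\mathfrak w$ acts by zero. Since $\mathfrak w$ is perfect, an extension of trivial modules is trivial. Note that $e_k\in U_{|k|}$ for $k\ne0$.

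**Lemma 1.** *Let $\mu(M)<\infty$. A chain of submodules of $M$ has at most $\mu(M)$ nontrivial factors. Moreover, $M$ has a finite filtration whose factors are trivial or simple.*

*Proof.* Let $M'\subset M$ be a submodule. For finite-dimensional $V'\subset M'$ and $V\subset M$ we have
$$\dim U_n(V'+V)\ge\dim U_nV'+\dim U_n\bar V,$$
where $\bar V$ is the image of $V$ in $M/M'$. Hence $\mu(M)\ge\mu(M')+\mu(M/M')$.

Finite-dimensional $\mathfrak w$-modules are trivial. So if $\mathfrak wv\ne0$, the spaces $U_nv$ increase strictly. Thus a nontrivial module has $\mu\ge1$, which gives the first claim.

Take a finite filtration with the largest possible number of nontrivial factors, and let $F$ be such a factor. If $F'$ is a proper submodule of $\mathfrak wF$, then $F/F'$ is nontrivial, so $F'$ is trivial by maximality. Hence $\mathfrak wF/(\mathfrak wF)^{\mathfrak w}$ is simple, while $F/\mathfrak wF$ and $(\mathfrak wF)^{\mathfrak w}$ are trivial. ∎

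**Proposition 2.** *If $\mu(M)<\infty$, then $M$ is differentiable.*

*Proof.* By Lemma 1 and (Q1), we may assume that $M$ is simple and nontrivial.

Suppose first that $e_0$ has an eigenvector. Then $M$ is a weight module with weights in one coset of $\mathbb Z$. Let $V$ be a finite-dimensional subspace of a weight space. For each $k\ge1$ the four elements $e_{\pm k},e_{\pm(k+1)}$ generate $\mathfrak w$, so they have no common kernel in $V$. Summing over $1\le k<n$ gives
$$(n-1)\dim V\le 2\sum_{0<|k|\le n}\dim e_kV\le2\dim U_nV,$$
since the spaces $e_kV$ have distinct weights. Hence $\dim V\le2\mu(M)$, and (Q1) applies.

Otherwise $M$ is torsion-free over $\mathbb C[e_0]$, of some rank $r\le\mu(M)$. Since $e_kp(e_0)=p(e_0-k)e_k$, the action extends to the localization $\mathbb C(y)^r\supset M$, where $y=e_0$. It has the form
$$(e_kv)(y)=B_k(y)\,v(y-k)$$
for matrices $B_k$ of rational functions.

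Choose a coset $\lambda+\mathbb Z$ avoiding the countably many poles of all the $B_k$. The same formula defines a module structure on the finitely supported functions $\lambda+\mathbb Z\to\mathbb C^r$. This is a weight module with multiplicities $r$, so it satisfies (Q1) for some $m$. Each operator in (Q1) is a rational matrix times a shift. That matrix vanishes on $\lambda+\mathbb Z$, hence identically. So $M$ is differentiable. ∎

## 4. The conformal superalgebra of $L$

In Sections 4 and 5, $L\supset\mathfrak w$ is simple and $\mu(L)<\infty$. The idea of deriving locality from (Q1) is due to Billig [B]. The module $\mathcal E$ below is a version of the $A$-cover of [BF].

A *field* is an element $a(z)\in L[[z^{\pm1}]]$. For $f\in A$ put $a[f]=\operatorname{Res}_zf(z)a(z)$. The ring $\mathcal D=A[D]$ acts on fields, with $t$ acting as $z$ and $D$ as $d/dz$. This action commutes with the action $u\cdot a=[u,a(z)]$ of $L$.

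Fields $a,b$ are *local* if a power of $z-w$ kills $[a(z),b(w)]$. Their products are $(a_{(n)}b)(w)=\operatorname{Res}_z(z-w)^n[a(z),b(w)]$. Locality is preserved by $\mathcal D$. For local $a,b$ the rules (3) hold, and
$$a[f]\cdot b=\sum_n\frac{f^{(n)}}{n!}\,a_{(n)}b,\qquad a_{(n)}b=\sum_j\binom nj(-t)^{n-j}\,(a[t^j]\cdot b).\tag{4}$$
Let $\langle a,b\rangle$ be the $\mathcal D$-span of all the $a_{(n)}b$. For $a,b$ of definite parity, (4) and skew-symmetry give
$$\langle a,b\rangle=\mathcal D\,(a[A]\cdot b)=\mathcal D\,(b[A]\cdot a).\tag{5}$$

Let $\ell$ be the field with $\ell[f]=f\partial$. Then $\ell_{(0)}\ell=-D\ell$, $\ell_{(1)}\ell=-2\ell$, and the higher products vanish. Proposition 2 says that for some $m$,
$$(z-w)^m[\ell(z),[\ell(w),u]]=0\qquad\text{for all }u\in L.\tag{6}$$

Let $\mathcal N$ be the space of fields local with $\ell$, and put
$$\mathcal F=\mathcal D\,(L\cdot\ell),\qquad \mathcal E=A\,([\mathfrak w,L]\cdot\ell).$$
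By (6), $\mathcal F\subset\mathcal N$. Also $\ell\in\langle\ell,\ell\rangle\subset\mathcal F$.

**Lemma 3.** *We have $\mathfrak w\cdot\mathcal N\subset\mathcal F$ and $\mathcal F=\mathfrak w\cdot\mathcal F=\mathcal D\mathcal E$. Any two fields in $\mathcal F$ are local.*

*Proof.* The first inclusion follows from (5). Applying $u\in L$ to $\ell_{(1)}\ell=-2\ell$ shows that $u\cdot\ell\in\langle\ell,u\cdot\ell\rangle$. By (5), this space lies both in $\mathfrak w\cdot\mathcal F$ and in $\mathcal D\mathcal E$. This proves the two equalities.

For locality we use the following remark. If a formal series is killed by $(x-y)^k$ and by a polynomial $q(x)$, possibly involving other variables, then it is killed by $q(y)^k$. Indeed, $q(y)\equiv q(x)$ modulo $x-y$.

Let $a,b\in\mathcal F$ and put $\Phi=[[\ell(x),a(y)],b(z)]$. For large $k$, the series $\Phi$ is killed by $(x-y)^k$, and the Jacobi identity gives
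$$(x-z)^k\Phi=(x-z)^k[\ell(x),[a(y),b(z)]].\tag{7}$$
By (6) and (7), $[\ell(w),\Phi]$ is killed by $(x-z)^k(x-w)^m$. By the remark, it is killed by a power of $(y-z)(y-w)$.

Now take coefficients in $x$ and use $\mathcal F=\mathfrak w\cdot\mathcal F$. It follows that, for all $a,b\in\mathcal F$, the series $[\ell(w),[a(y),b(z)]]$ is killed by a power of $(y-z)(y-w)$. By symmetry it is also killed by a power of $(y-z)(z-w)$. These two polynomials differ by $(y-z)^2$, so the series is killed by a power of $y-z$.

Returning to (7), we see that $\Phi$ is killed by $(x-z)^k$ times a power of $y-z$. By the remark, it is killed by a power of $y-z$. Taking coefficients in $x$ and using $\mathcal F=\mathfrak w\cdot\mathcal F$ once more proves locality. ∎

Let $\mathcal C$ be the smallest $\mathcal D$-module of fields that contains $\mathcal F$ and is closed under the products. By Dong's lemma its fields are pairwise local. So $\mathcal C$ is a conformal superalgebra over $(A,\partial)$.

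**Lemma 4.** *The space $\mathcal C$ is $L$-stable, and $L=\{a[1]:a\in\mathcal C\}$. The conformal superalgebra $\mathcal C$ is simple and has no $A$-torsion. The Lie superalgebra $L$ is finitely generated.*

*Proof.* Let $u\in L$, $v\in\mathfrak w$ and $a\in\mathcal F$. Apply $u$ to the locality relation between $\ell$ and $a$. Since $u\cdot\ell$ is local with $a$, we get $u\cdot a\in\mathcal N$. Hence
$$u\cdot(v\cdot a)=v\cdot(u\cdot a)+[u,v]\cdot a\ \in\ \mathcal F+\langle u\cdot\ell,a\rangle\subset\mathcal C .$$
So $L\cdot\mathcal F\subset\mathcal C$. Since $L$ acts by derivations of the products, $L\cdot\mathcal C\subset\mathcal C$.

Let $\mathcal I\subset\mathcal C$ be a nonzero graded $L$-stable $\mathcal D$-submodule. Then $\{a[1]:a\in\mathcal I\}$ is a nonzero ideal of $L$, so it equals $L$. Taking $\mathcal I=\mathcal C$ and using (4), we see that the ideals of $\mathcal C$ are exactly its graded $L$-stable $\mathcal D$-submodules. For general $\mathcal I$, (5) gives $L\cdot\ell\subset\mathcal I$. Therefore $\mathcal I=\mathcal C$.

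The $A$-torsion of $\mathcal C$ is an $L$-stable $\mathcal D$-submodule. It does not contain $\ell$, so it is zero.

The coefficients of $\mathcal F$ lie in $[\mathfrak w,L]$, so $[\mathfrak w,L]$ generates $L$. Lift one nonzero vector from each simple factor in Lemma 1. The quotient of $L$ by the $\mathfrak w$-submodule generated by these vectors is trivial, so that submodule contains $[\mathfrak w,L]$. Thus these vectors and $e_{\pm1},e_{\pm2}$ generate $L$. ∎

The element $a[1]$ acts on $\mathcal C$ as $a_{(0)}$, and $L$ acts faithfully. Therefore
$$L\cong\operatorname{Inn}\mathcal C:=\{a_{(0)}:a\in\mathcal C\}\subset\operatorname{End}\mathcal C.\tag{8}$$

Put $T=\ell_{(0)}$ and $\nabla=D+T$. Both are derivations of the products, and they commute. The operator $T$ is $A$-linear, while $\nabla(fa)=f'a+f\nabla a$. We have $\nabla\ell=0$ and $\nabla(u\cdot\ell)=[\partial,u]\cdot\ell$. So $\mathcal E$ is $\nabla$-stable, and Lemma 3 gives
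$$T\mathcal C\subset\mathcal F=\sum_{j\ge0}T^j\mathcal E.\tag{9}$$

**Lemma 5.** *The $A$-module $\mathcal E$ has finite rank.*

*Proof.* Fix $v\in L$. By (6), the linear map $f\otimes g\mapsto f\,([g\partial,v]\cdot\ell)$ kills the ideal of $A\otimes A$ generated by $(t\otimes1-1\otimes t)^m$. Modulo this ideal, $t^k\otimes t^s$ is a linear combination of the elements $t^j\otimes t^{k+s-j}$ with $0\le j<m$.

Now let $u_1,\dots,u_r\in[\mathfrak w,L]$. By the previous paragraph there are a finite-dimensional $V\subset L$ and a constant $c$ such that
$$t^k(u_i\cdot\ell)\in\sum_{j=0}^{m-1}t^j\big((U_{n+c}V)\cdot\ell\big)\qquad(0\le k\le n).$$
If the $u_i\cdot\ell$ are independent over $A$, then $r(n+1)\le m\dim U_{n+c}V$ for all $n$. Hence $r\le m\,\mu(L)$. ∎

## 5. Descent

**Proposition 6.** *There exist a curve $X$ as in Section 1, a finite simple conformal superalgebra $R$ over $\mathbb C$ with Virasoro element $\ell$, a linear algebraic group $G$ acting rationally on $R$ and fixing $\ell$, and a $G$-torsor $\operatorname{Spec}B\to X$ with connection, such that*
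$$\mathcal C\cong(B\otimes R)^G.$$
*Moreover, the inclusion $\mathfrak w\subset L$ extends to an embedding $\operatorname{Der}\mathcal O(X)\subset L$.*

*Proof.* **Step 1: splitting.** Let $\mathbb K=\mathbb C(t)$ and $\mathcal C_{\mathbb K}=\mathbb K\otimes_A\mathcal C$. By Lemma 4, $\mathcal C_{\mathbb K}$ is simple and contains $\mathcal C$. By Lemma 5, $(\mathbb K\otimes_A\mathcal E,\nabla)$ is a finite-dimensional differential module. Let $\Omega$ be its Picard–Vessiot field and $G$ its differential Galois group. Put
$$R=\ker\big(\nabla\text{ on }\Omega\otimes_A\mathcal C\big).$$
This is a conformal superalgebra over $\mathbb C$ with Virasoro element $\ell$.

Let $V^0$ be the finite-dimensional space of horizontal vectors in $\Omega\otimes_A\mathcal E$. The $\Omega$-span of the subalgebra of $R$ generated by $V^0$ contains $\mathcal E$ and is closed under $D$ and the products. So it is all of $\Omega\otimes_A\mathcal C$. Horizontal vectors that are independent over $\mathbb C$ are independent over $\Omega$. Hence $V^0$ generates $R$, the group $G$ acts rationally on $R$, and
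$$\Omega\otimes_A\mathcal C=\Omega\otimes_{\mathbb C}R,\qquad \mathcal C_{\mathbb K}=(\Omega\otimes R)^G.$$

If $I\subset R$ is a $G$-stable ideal, then $(\Omega\otimes I)^G$ is an ideal of $\mathcal C_{\mathbb K}$, and it spans $\Omega\otimes I$ by Picard–Vessiot theory. So $I=0$ or $I=R$. In particular $R$ is perfect and centerless.

Torsion elements for $\mathbb C[D]$ are central, so $T=-D$ is injective on $R$. By (9), $TR\subset\mathbb C[T]V^0$. Hence $R$ is finitely generated over $\mathbb C[D]$.

Since $R$ is perfect, its quotients by maximal ideals are simple, and $R$ maps onto the product of any finitely many of them. Each has positive rank, so there are only finitely many maximal ideals. Their intersection is $G$-stable, hence zero. Thus $R=R_1\times\dots\times R_k$ with simple factors, which $G$ permutes transitively.

Let $G_1$ be the stabilizer of $R_1$, and let $\mathbb K'=\Omega^{G_1}$, a finite extension of $\mathbb K$. Projection to $R_1$ identifies $\mathcal C_{\mathbb K}$ with $(\Omega\otimes R_1)^{G_1}$. We now replace $R$ by $R_1$, $G$ by the image of $G_1$ in $\operatorname{Aut}R_1$, and $\Omega$ by the fixed field of the kernel. Then $R$ is simple, $\Omega/\mathbb K'$ is a Picard–Vessiot extension with group $G$, and
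$$\mathcal C_{\mathbb K}=(\Omega\otimes R)^G,\qquad \Omega\otimes_{\mathbb K'}\mathcal C_{\mathbb K}=\Omega\otimes R.$$
In particular $\mathcal C_{\mathbb K}$ is a conformal superalgebra over $\mathbb K'$.

**Step 2: the curve.** Put
$$O=\{h\in\mathbb K':h\ell\in\mathcal C\}.$$
This is an $A$-module containing $A$, and $\mathbb KO=\mathbb K'$. It is $\partial$-stable because $\nabla(h\ell)=h'\ell$. The set $\{a\in\mathcal C:Oa\subset\mathcal C\}$ is an $L$-stable $\mathcal D$-submodule containing $\ell$, so it is $\mathcal C$. Hence $O$ is a ring and $\mathcal C$ is an $O$-module.

By (3),
$$(h\ell)_{(0)}(g\ell)=-hg\,D\ell-2h'g\,\ell .$$
Since $(Da)[1]=0$, it follows that $h\partial\mapsto(h\ell)[1]$ is a Lie algebra homomorphism $O\partial\to L$ extending $\mathfrak w\subset L$. It is injective because $\ell$ and $D\ell$ are linearly independent in $R$.

The ring $O$ is noetherian by the Krull–Akizuki theorem. Let $A'$ be the integral closure of $A$ in $\mathbb K'$. The ring $OA'$ is finite over $O$. It is integrally closed, being an overring of the Dedekind domain $A'$. So it is the normalization of $O$, and it is $\partial$-stable by Seidenberg's theorem [S]. The conductor of $OA'$ in $O$ is therefore a nonzero $\partial$-stable ideal. It meets $A$ in a nonzero $\partial$-stable ideal, which must be $A$. Hence $O=OA'$.

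Thus $O$ is the ring of functions on the smooth projective curve of $\mathbb K'$ that are regular outside some set $\Sigma$. This set contains the zeros and poles of $t$. It also contains the ramification points of $t$, since $\partial$ preserves the localizations of $O$.

Suppose $\Sigma$ were infinite. Allowing poles at one further point at a time would give an infinite chain of $\mathfrak w$-submodules of $O\partial\subset L$. Each factor would be nontrivial, since $[\partial,h\partial]=h'\partial$ has a pole at the new point whenever $h$ does. This contradicts Lemma 1. So $\Sigma$ is finite, and $O=\mathcal O(X)$ for a curve $X$ étale over $\mathbb C^\times$.

**Step 3: no singularities on $X$.** We claim that $U\cap\mathcal C$ is a finitely generated $O$-module for every finite-dimensional $\mathbb K'$-subspace $U\subset\mathcal C_{\mathbb K}$.

Let $\mathcal M$ be the $O$-algebra of operators on $\mathcal C_{\mathbb K}$ generated by the parity operator and all $a_{(n)}$ with $a\in\mathcal C$. Its elements are $\mathbb K'$-linear and preserve $\mathcal C$.

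The space $R$ is irreducible under the parity operator and the $r_{(n)}$ with $r\in R$, because $R$ is simple and $D=-\ell_{(0)}$. It has countable dimension, so its commutant is $\mathbb C$. By Jacobson's density theorem, the algebra generated by these operators induces every linear map from a finite-dimensional subspace of $R$ into $R$.

Each $r\in R$ is a sum $\sum\omega_ia_i$ with $\omega_i\in\Omega$ and $a_i\in\mathcal C$. By (3), on any finite-dimensional subspace of $\Omega\otimes R$ the operator $r_{(n)}$ is an $\Omega$-linear combination of elements of $\mathcal M$. Hence $\mathcal M|_U$ spans $\Omega\otimes_{\mathbb K'}\operatorname{Hom}_{\mathbb K'}(U,\mathcal C_{\mathbb K})$ over $\Omega$. It therefore spans $\operatorname{Hom}_{\mathbb K'}(U,\mathcal C_{\mathbb K})$ over $\mathbb K'$.

So for each $\lambda\in U^*$ there is a nonzero $h\in O$ such that the map $u\mapsto h\lambda(u)\ell$ comes from $\mathcal M$. By the definition of $O$, this gives $h\lambda(U\cap\mathcal C)\subset O$. Letting $\lambda$ run through a basis of $U^*$ proves the claim.

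**Step 4: the torsor.** For a finite-dimensional $G$-module $V$, consider the differential module $(\Omega\otimes V)^G$ over $\mathbb K'$. A *lattice* in it is a finitely generated $\nabla$-stable $O$-submodule that spans it. Finitely generated $O$-modules with connection are projective. Hence a lattice is unique if it exists, and lattices are compatible with sums, subquotients, duals and tensor products.

By Step 3, for $V\subset R$ the intersection of $(\Omega\otimes V)^G$ with $\mathcal C$ is a lattice. Some such $V$ is faithful, so a lattice exists for every $V$. We obtain an exact tensor functor from $G$-modules to vector bundles with connection on $X$.

By Tannaka duality this functor is $V\mapsto(B\otimes V)^G$ for a $G$-torsor $\operatorname{Spec}B\to X$ with connection. Concretely, $B\subset\Omega$ is the union of the lattices in the Picard–Vessiot ring. Taking the union over all $V\subset R$ gives $\mathcal C=(B\otimes R)^G$. ∎

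## 6. Twisted forms and the proof of Theorem A

Now let $X,R,\ell,G,B$ be arbitrary data of the kind in Proposition 6. Put $O=\mathcal O(X)$ and $\mathcal C=(B\otimes R)^G$. The operator $\nabla=D+\ell_{(0)}$ sends $b\otimes r$ to $b'\otimes r$. Since $X$ is affine, the functor $V\mapsto(B\otimes V)^G$ is exact on rational $G$-modules.

**Lemma 7.** *The Lie superalgebra $\operatorname{Inn}\mathcal C$ is simple, contains $\mathfrak w$, has linear growth, and satisfies $\mu<\infty$.*

*Proof.* As in Step 2 above, $f\partial\mapsto(f\ell)_{(0)}$ embeds $\mathfrak w$.

We first show that $\mathcal C$ is simple over $O$. An ideal $\mathcal I$ is stable under $D$ and $\ell_{(0)}$, hence under $\nabla$. So $\mathcal I$ and $\mathcal C/\mathcal I$ are unions of vector bundles with connection, and each is zero if its fiber at a point is zero. For $a=\sum b_i\otimes r_i\in\mathcal C$, formula (3) gives
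$$\sum_{j\ge0}\frac{(-1)^j}{j!}(\nabla^ja)_{(n+j)}=\sum_ib_i\otimes(r_i)_{(n)}.$$
The left side is a finite sum on each vector and preserves $\mathcal I$. Thus the fiber of $\mathcal I$ at a point is an ideal of $R$. So $\mathcal I=0$ or $\mathcal I=\mathcal C$.

Let $J$ be a nonzero ideal of $\operatorname{Inn}\mathcal C$. The set
$$\{a\in\mathcal C:(ha)_{(0)}\in J\text{ for all }h\in O\}$$
is an $O[D]$-submodule stable under $\operatorname{Inn}\mathcal C$. It is an ideal, because $a_{(n)}=\sum_j\binom nj(-t)^{n-j}(t^ja)_{(0)}$. It contains $J\mathcal C\ne0$, so it equals $\mathcal C$. Hence $J=\operatorname{Inn}\mathcal C$.

For the growth, choose a finite-dimensional $G$-submodule $V$ with $R=\mathbb C[D]V$. Choose $O$-generators $a_1,\dots,a_r$ of $(B\otimes V)^G$. By exactness, the $a_i$ generate $\mathcal C$ over $O[D]$. Let $F_n$ be the span of the operators $(fa_i)_{(0)}$, where $f\in O$ has poles of order at most $n$ at the points at infinity. Then $\dim F_n=O(n)$.

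Since $(fDa)_{(0)}=-(f'a)_{(0)}$, the spaces $F_n$ exhaust $\operatorname{Inn}\mathcal C$. The derivation $\partial$ raises pole orders by a bounded amount, so (3) gives $[F_m,F_n]\subset F_{m+n+c}$ for a constant $c$. This proves both linear growth and $\mu<\infty$. ∎

Let $\mathfrak a$ be the annihilation algebra of $R$, and put $\tau=\ell_0$. Then $[\tau,r_n]=nr_{n-1}$, so $\operatorname{ad}\tau$ is surjective. An even inner derivation of a nonzero finite-dimensional Lie superalgebra is never surjective. This excludes $\mathfrak a=\mathfrak g[[x]]$. By (Q2), $\mathfrak a$ modulo its center is an algebra $\mathfrak s$ in the table. Put
$$\mathcal S=(B\hat\otimes\mathfrak s)^G,\qquad H_\tau=\{s\in\mathcal S:s'=[\tau,s]\}.$$

**Lemma 8.** *We have $\operatorname{Inn}\mathcal C\cong[H_\tau,H_\tau]$. If $\mathfrak a$ is centerless, then $H_\tau=[H_\tau,H_\tau]$.*

*Proof.* Define the Taylor map
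$$\theta:B\otimes R\to B\hat\otimes\mathfrak a,\qquad b\otimes r\mapsto\sum_n\frac{b^{(n)}}{n!}\otimes r_n .$$
From (3) and the Leibniz rule we get $\theta D=0$ and $\theta(a_{(0)}c)=[\theta a,\theta c]$. Also $\theta a$ acts on $B\otimes R$ as $a_{(0)}$.

Write $R=\mathbb C[D]\otimes V$. Then $B\otimes R=(B\otimes V)\oplus D(B\otimes R)$. A solution of $s'=[\tau,s]$ in $B\hat\otimes\mathfrak a$ is determined by its component in $B\otimes V_0$, which is arbitrary. So $\theta$ maps $B\otimes R$ onto the space of solutions. By exactness, it maps $\mathcal C$ onto the space of $G$-invariant solutions.

A central element of $\mathfrak a$ commutes with $\tau$, so it is $v_0$ for some $v\in V$. The identity $[v_0,r_n]=(v_{(0)}r)_n$ shows that it acts on $R$ by zero. So $\mathfrak s$ acts on $R$, and it acts faithfully because it is simple. Hence $\operatorname{Inn}\mathcal C$ is isomorphic to the image of $\theta(\mathcal C)$ in $H_\tau$.

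Given two elements of $H_\tau$, lift them to $B\hat\otimes\mathfrak a$. The lifts are invariant solutions modulo the center, so their bracket is an invariant solution. Thus the image of $\theta(\mathcal C)$ contains $[H_\tau,H_\tau]$. It is perfect by Lemma 7, so it equals $[H_\tau,H_\tau]$. If $\mathfrak a=\mathfrak s$, the image is all of $H_\tau$. ∎

The next lemma is a version with parameters of a conjugation argument in [FK, §2].

**Lemma 9.** *Suppose that $G$ fixes $\partial_x\in\mathfrak s$. For even $b\in\mathcal S_{\ge0}$, the derivation $\delta_b(s)=s'-[\partial_x+b,s]$ is conjugate to $\delta_0$ by an automorphism of $\mathcal S$.*

*Proof.* Let $b\in\mathcal S_{\ge j}$ with $j\ge0$. The map $\operatorname{ad}\partial_x:\mathfrak s_{j+d}\to\mathfrak s_j$ is onto. By exactness there is an even $c\in\mathcal S_{\ge j+d}$ with $[\partial_x,c]\equiv b$ modulo $\mathcal S_{\ge j+1}$. Then $\delta_bc\equiv-b$ modulo $\mathcal S_{\ge j+1}$, and
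$$e^{\operatorname{ad}c}\,\delta_b\,e^{-\operatorname{ad}c}=\delta_b-\operatorname{ad}\big(\delta_bc+\tfrac12[c,\delta_bc]+\cdots\big)=\delta_{\tilde b}$$
with $\tilde b\in\mathcal S_{\ge j+1}$. Repeat this step. The product of the resulting automorphisms converges. ∎

**Proof of Theorem A.**

*(1) implies (2).* Fix a finite generating set. Let $L^{(n)}$ be the span of its brackets of length at most $n$, so that $\dim L^{(n)}\le Cn$. Choose $c$ with $e_{-2},\dots,e_2\in L^{(c)}$. If $V\subset L^{(k)}$, then $U_nV\subset L^{(k+cn)}$. So $\mu(L)\le cC$.

*(2) implies (3).* By (8), Proposition 6 and Lemma 8, $L\cong[H_\tau,H_\tau]$. We must normalize $\tau$ and the structure group.

We have $\tau\notin\mathfrak s_{\ge0}$. Otherwise $\operatorname{ad}\tau$ would be surjective, hence bijective, on every $\mathfrak s/\mathfrak s_{\ge j}$, although it kills $\tau$. The even part of $\mathfrak s_{<0}$ is $\mathbb C\partial_x$. So after rescaling by the grading, $\tau=\partial_x+b$ with $b\in\mathfrak s_{\ge0}$. The induction of Lemma 9, with constant coefficients and no group, conjugates $\tau$ to $\partial_x$. We may therefore assume $\tau=\partial_x$.

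Now $G$ maps to the stabilizer $Z$ of $\partial_x$ in $\operatorname{Aut}\mathfrak s$. In the notation of (Q3), $\exp(y)g$ fixes $\partial_x$ if and only if $g\partial_x=\partial_x$ and $y\partial_x=0$. Hence
$$Z=\exp(\operatorname{ad}\mathfrak n)\rtimes G_{\mathfrak s},\qquad \mathfrak n=\{y\in\mathfrak s_{\ge1}\text{ even}:[\partial_x,y]=0\}.$$
The nilpotent algebra $\mathfrak n$ is finite-dimensional, since its elements do not depend on $x$. So $Z$ is a linear algebraic group. It acts faithfully on $\mathfrak s/\mathfrak s_{\ge j}$ for large $j$, so the homomorphism $G\to Z$ is algebraic.

Let $P_Z$ be the induced $Z$-torsor with connection. Let $P=P_Z/\exp(\operatorname{ad}\mathfrak n)$, a $G_{\mathfrak s}$-torsor with connection. The isomorphisms $P_Z\cong P\times^{G_{\mathfrak s}}Z$ that lift the identity of $P$ form a torsor under a twisted form of $\exp(\operatorname{ad}\mathfrak n)$. This group scheme is a successive extension of vector bundles, and $X$ is affine. So such an isomorphism exists.

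Under this isomorphism the two connections differ by $\operatorname{ad}b$ for an even $b\in\mathcal S_{\ge1}$. By Lemma 9, $H_\tau$ is isomorphic to the algebra $H$ of (2). Hence $L\cong\mathfrak L(\mathfrak s,X,P)$.

*(3) implies (1), and the last assertion.* Apply Lemmas 7 and 8 to the standard model of $\mathfrak s$ in (Q2), with $G=G_{\mathfrak s}$. They show that $\mathfrak L(\mathfrak s,X,P)$ is simple, contains $\mathfrak w$, has linear growth, and satisfies $\mu<\infty$. It is finitely generated by Lemma 4. ∎

If $L$ is purely even, then so are $R$ and $\mathfrak s$. In that case $\mathfrak s=W(1,0)$ and $L\cong\operatorname{Der}\mathcal O(X)$.

## 7. Proof of Theorem B

### Part (a)

First let $L$ be $\mathbb Z$-graded as in the statement. The space $U_nV$ lies in at most $cn+c_V$ homogeneous components, with $c$ independent of $V$. So $\mu(L)<\infty$.

The degree derivation restricts to a locally finite derivation of $\mathfrak w$. All derivations of $\mathfrak w$ are inner, and comparing highest and lowest terms shows that only the multiples of $e_0$ are ad-locally finite. So $e_0$ has degree $0$, and $\operatorname{ad}e_0$ is locally finite on $L$. It remains to prove the first sentence of (a).

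**Step 1: we may assume $X=\mathbb C^\times$.** Since $O\partial\subset L$, the operator $t\partial$ is locally finite on $O$. An algebraic function killed by a power of $t\partial-\alpha$ is a multiple of $t^\alpha$. Hence $O=\mathbb C[t^{\pm1/k}]$ for some $k$.

If $k>1$, replace $\mathfrak w$ by the larger Witt algebra $O\partial$. The new $e_0$ is $k$ times the old one, and condition (1) of Theorem A does not depend on the embedding. So the hypotheses persist. By Lemma 1, applied to the original $\mathfrak w$, this process stops. Thus we may assume $O=A$ and $\mathbb K'=\mathbb K$.

**Step 2: the connection has regular singularities.** On $\mathcal C$ put $\Theta a=e_0\cdot a+tDa$. By (4), $\Theta=t\nabla+\ell_{(1)}$. In particular $\Theta\ell=-2\ell$, so
$$\Theta\big(t^k(u\cdot\ell)\big)=t^k\big(([e_0,u]+(k-2)u)\cdot\ell\big).$$
Thus $\Theta$ preserves $\mathcal E$ and is locally finite on it.

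The operator $\ell_{(1)}=\Theta-t\nabla$ also preserves $\mathcal E$. It is $A$-linear and commutes with $\nabla$, so its characteristic polynomial on $\mathbb K\otimes_A\mathcal E$ has constant coefficients. Therefore $t\nabla$ is a difference of commuting locally finite operators, and so it is locally finite on $\mathcal E$.

It follows that $\mathbb K\otimes_A\mathcal E$ is a quotient of an Euler system, that is, one in which $t\nabla$ has a constant matrix. So it has regular singularities at $0$ and $\infty$. Every bundle associated with $P$ lies in the tensor category that it generates, so $P$ has regular singularities too. By the Riemann–Hilbert correspondence, $P=P_\sigma$ is determined by its monodromy $\sigma\in G_{\mathfrak s}$.

**Step 3: only the class of $\sigma$ in $G_{\mathfrak s}/I_{\mathfrak s}$ matters.** This step follows the cohomological argument of [CP]. Suppose that $\sigma$ and $\sigma'$ have conjugate images in $G_{\mathfrak s}/I_{\mathfrak s}$. Then $P_\sigma/I_{\mathfrak s}\cong P_{\sigma'}/I_{\mathfrak s}$ as torsors with connection.

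The lifts of this isomorphism to an isomorphism of torsors $P_\sigma\cong P_{\sigma'}$ form a torsor under a twisted form of $I_{\mathfrak s}$. By (Q4), a lift exists. The two connections then differ by $\operatorname{ad}b$ for an even $b\in\mathcal S_{\ge0}$. By Lemma 9 they give isomorphic algebras.

**Step 4: the list.**

For $W(1,N)$ and $E(1,6)$ the quotient $G_{\mathfrak s}/I_{\mathfrak s}$ is trivial. We obtain $W(N)$ and $CK(6)$.

For $K(1,N)$ the quotient has order two, and we may take $\sigma$ to be the identity or a reflection. Then $(B\otimes R)^{G_{\mathfrak s}}$ is the usual twisted loop conformal superalgebra, and Lemma 8 gives $K^\pm(N)$.

For $S(1,N)$ the quotient is $\mathbb G_m$ when $N$ is odd, the affine group $\mathbb G_m\ltimes\mathbb G_a$ when $N\ge4$ is even, and $PGL_2$ when $N=2$. Every semisimple class is represented by a scalar substitution of the $\xi_i$. For even $N$ there is exactly one other class, represented by any nontrivial element of $\mathbb G_a$.

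Fix such a representative $\sigma$. Let $\hat H$ consist of the vector fields with coefficients in $\mathbb C[t^\alpha\ (\alpha\in\mathbb C),\log t]\otimes\Lambda(\xi)$ that preserve $dt\,d\xi$ and are invariant under analytic continuation around $0$ combined with $\sigma$. Taylor expansion gives $[\hat H,\hat H]\subset H\subset\hat H$. Since $H$ is perfect by Lemma 8, we have $L\cong[\hat H,\hat H]$.

In invariant coordinates, the invariant vector fields are those with Laurent polynomial coefficients. There are two cases.

- If $\sigma$ is scalar, invariant coordinates are $t$ and $\eta_i=t^\alpha\xi_i$ for a suitable $\alpha$. The volume form becomes $t^\gamma dt\,d\eta$ for some $\gamma$. So $L\cong S(N;\gamma)$.
- If $\sigma$ is unipotent, we may choose it so that $u=t+\nu\log t$ and the $\xi_i$ are invariant coordinates. Then $t=u-\nu\log u$ and $dt\,d\xi=(1-u^{-1}\nu)\,du\,d\xi$. So $L\cong S^{\log}(N)$.

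This proves (a). ∎

### Part (b)

Put $\rho=1-t^{-1}\nu$ and $L=S^{\log}(N)$. By Step 4, $L$ is one of the algebras (2), so it is simple.

Set $\deg t=\deg\xi_1=1$ and $\deg\xi_i=0$ for $i>1$. Then $\rho$ is homogeneous, so $L$ is $\mathbb Z$-graded with components of bounded dimension.

A field $Y=f\partial+\sum g_i\partial_i$ of definite parity preserves $\rho\,dt\,d\xi$ exactly when
$$\partial(\rho f)+\sum_i(-1)^{p(g_i)}\partial_i(\rho g_i)=0.\tag{10}$$
The fields
$$Y_f=\rho^{-1}f\,\partial+\frac{f'}{N}\sum_i\xi_i\partial_i\qquad(f\in A)$$
satisfy (10), and $[Y_f,Y_g]=Y_{fg'-f'g}$. They form a graded Witt subalgebra of $L$.

The traceless linear fields in the $\xi_i$ satisfy (10) and form a copy of $\mathfrak{sl}_N$ in $L$. For nonzero $f\in A$, the fields $\rho^{-1}f\partial_i$ also satisfy (10). They span a nontrivial simple $\mathfrak{sl}_N$-module, so they too lie in $L$.

Suppose that $h\in L_{\bar0}$ is ad-diagonalizable with finite-dimensional eigenspaces. Let $\mathcal O=A\otimes\Lambda(\xi)$, and let $J$ be the ideal generated by the $\xi_i$.

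*We first linearize $h$.* Reduction modulo $J$ maps $L_{\bar0}$ onto $\mathfrak w$. So $h$ reduces to $ct\partial$ with $c\ne0$. Reduction also gives an $h$-equivariant map $L_{\bar1}\to\operatorname{Hom}_A(J/J^2,A)$, which is onto because of the fields $\rho^{-1}f\partial_i$. Hence $h$ is diagonalizable on this $A$-module.

Multiplication by $t$ shifts eigenvalues by $c\ne0$, so this module has an $A$-basis of eigenvectors. The same then holds for its dual $J/J^2$. Thus $h$ is diagonalizable on $\operatorname{gr}_J\mathcal O$, and locally finite on $\mathcal O$.

Let $h=h_s+h_n$ be its Jordan decomposition into derivations of $\mathcal O$. Lift $t$ and an eigenbasis of $J/J^2$ to eigenvectors of $h_s$ of the same parity. This gives new coordinates $u,\eta_1,\dots,\eta_N$ on $\mathcal O$ in which
$$h_s=cu\,\partial_u+\sum_ia_i\eta_i\partial_{\eta_i}.$$
On $W(N)$ the operator $\operatorname{ad}h_s$ is diagonalizable. The operator $\operatorname{ad}h_n$ commutes with it and is nilpotent, since $h_n$ raises the $J$-adic filtration. As $\operatorname{ad}h$ is diagonalizable on $L$, we get $[h_n,L]=0$.

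In particular $h_n$ commutes with $\rho^{-1}\partial_i$, with $t\rho^{-1}\partial_i$, and with $\xi_j\rho^{-1}\partial_i=\xi_j\partial_i$ for $j\ne i$. This forces $h_n(t)=h_n(\xi_j)=0$ for all $j$. So $h=h_s$.

*We now compute a residue.* Write $\int F\,d\xi$ for the coefficient of $\nu$ in $F$. If $Y$ satisfies (10), then for every $F\in\mathcal O$,
$$\int\rho\,Y(F)\,d\xi=\frac d{dt}\int\rho\,Y(t)F\,d\xi .$$
Apply this to both terms of $[Y,Y'](t)$, where $Y$ and $Y'$ satisfy (10). The two contributions cancel, so $\int\rho\,[Y,Y'](t)\,d\xi=0$. Hence $\int\rho\,Y(t)\,d\xi=0$ for all $Y\in L$.

This argument is valid in any coordinates. Write the volume form as $\tilde\rho\,du\,d\eta$ and take $Y=h$. We obtain $cu\int\tilde\rho\,d\eta=0$.

On the other hand, the Berezin integral over the supercircle $|t|=1$ does not depend on the coordinates. Therefore
$$\operatorname{Res}_u\int\tilde\rho\,d\eta=\operatorname{Res}_t\int\rho\,d\xi=-1 .$$
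This is a contradiction, so no such $h$ exists.

In every algebra of (1), the element $e_0$ of the standard Witt subalgebra is ad-diagonalizable with finite-dimensional eigenspaces. So none of them is isomorphic to $S^{\log}(N)$. ∎
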